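# Every eigenfunction is extremal: the Siciak–Zaharjuta problem on Grauert tubes of hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zelditch proved that the supremum of $\lambda^{-1}\log|\psi|$, over normalized sums $\psi$ of eigenfunctions of frequency at most $\lambda$, converges to the Grauert tube function. We show that on a compact hyperbolic manifold of any dimension the supremum can be removed. A sequence of such sums has this limit if and only if its mass near the top frequency is not exponentially small. In particular, the complex zeros of every sequence of eigenfunctions equidistribute. The proof combines a directional uncertainty principle with Ratner's theorem.

## 1. Introduction

Let $M$ be a compact connected real analytic Riemannian manifold of dimension $n\ge2$, with orthonormal eigenfunctions $\Delta\phi_j=\lambda_j^2\phi_j$. Write $\tau=\sqrt\rho$ for the Grauert tube function, so that $\tau(\exp_x iv)=|v|$, and put $M_R=\{\tau<R\}$. A function and its holomorphic extension are denoted by the same letter. Let $\Pi_I$ be the spectral projector of $\sqrt\Delta$, and let $\mathcal H^\lambda$ be the range of $\Pi_{[0,\lambda]}$.

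The main theorem of Zelditch's paper [Z2], normalized as in its proof, states that
$$\sup_{\psi\in\mathcal H^\lambda,\ \|\psi\|=1}\frac1\lambda\log|\psi(z)|=\frac1{2\lambda}\log\Pi_{[0,\lambda]}(z,\bar z)\longrightarrow\tau(z).\tag{1.1}$$
We ask which individual functions attain this limit.

### Previous results

Formula (1.1) has been refined to a two-term Weyl law [Z3] and to scaling asymptotics [CR]. These asymptotics concern sums over spectral windows.

For individual eigenfunctions, Zelditch [Z1] proved that $\lambda_j^{-1}\log|\phi_j|\to\tau$ in $L^1_{\rm loc}$ along a subsequence of density one, if the geodesic flow is ergodic. His argument covers the whole sequence whenever all semiclassical measures have full support. Full support is known in the following cases:

- negatively curved surfaces, by Dyatlov–Jin [DJ] and Dyatlov–Jin–Nonnenmacher [DJN];
- Hecke eigenfunctions for which arithmetic quantum unique ergodicity is known, by Lindenstrauss and Shem-Tov–Silberman (see the survey in [KM]);
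- hyperbolic manifolds with no compact immersed totally geodesic submanifold of dimension $2,\dots,n-1$, by Kim–Miller [KM], using Cohen's fractal uncertainty principle [C].

On a general hyperbolic manifold, Kim and Miller show that the support contains the cosphere bundle of some compact totally geodesic submanifold. To my knowledge, full support remains open.

Theorem 4 of [Z2] asserts equidistribution of complex zeros for the whole sequence on locally symmetric manifolds. Its proof, however, needs a Haar component in every semiclassical measure. This input comes from the higher rank results of [AS] and is not available for hyperbolic manifolds.

### New results

**Theorem A.** *Let $M$ be a compact connected manifold of constant curvature $-1$ and dimension $n\ge2$, with maximal Grauert tube $M_{\pi/2}$. Let $\Lambda_k\to\infty$, let $\psi_k\in\mathcal H^{\Lambda_k}$ be unit vectors, and put $v_k=\Lambda_k^{-1}\log|\psi_k|$. The following are equivalent.*

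*(i) For every $\delta>0$, $\ \Lambda_k^{-1}\log\|\Pi_{[(1-\delta)\Lambda_k,\Lambda_k]}\psi_k\|\to0$.*

*(ii) $v_k(z_k)-\tau(z_k)\to0$ for some sequence $z_k$ in a compact subset of $M_{\pi/2}\setminus M$.*

*(iii) $v_k\to\tau$ in $L^1_{\rm loc}(M_{\pi/2})$.*

*In particular, (iii) holds for every sequence of normalized eigenfunctions of frequency $\Lambda_k$, and for every normalized sequence with spectrum in $[\Lambda_k-o(\Lambda_k),\Lambda_k]$.*

Thus a single term of the sum in (1.1) already has the full limit, and a sequence that is extremal at one nonreal point is extremal throughout the tube. This is an analogue in several variables of the Jentzsch–Szegő theorems for polynomials [BSS].

**Corollary B.** *Let $M$ be as in Theorem A.*

1. *Under (i), the zero currents satisfy $\Lambda_k^{-1}[Z_{\psi_k}]\to\frac i\pi\partial\bar\partial\tau$.*
2. *Under (i), the maximal vanishing order of $\psi_k$ on $M$ is $o(\Lambda_k)$.*
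3. *For every $E\subset M$ of positive measure and every $\epsilon>0$ there is $\delta>0$ such that, for all large $\lambda$ and all $\psi\in\mathcal H^\lambda$,*
$$\|\Pi_{[(1-\delta)\lambda,\lambda]}\psi\|\le e^{\epsilon\lambda}\|\psi\|_{L^2(E)}+e^{-\delta\lambda}\|\psi\|.$$

Part 2 improves the Donnelly–Fefferman bound $O(\lambda)$ [DF] on these manifolds.

The eigenfunction case of Theorem A is new in dimensions $n\ge3$, where it removes the hypothesis on totally geodesic submanifolds. The statement for sums is, to my knowledge, new even for surfaces. It covers sequences whose $L^2$ mass concentrates at a point, such as the normalizations of $\chi((\sqrt\Delta-\lambda)/\sqrt\lambda)\delta_x$ with $\chi\in C_c^\infty(-1,0)$.

The width $o(\lambda)$ is optimal. By Weyl's law, the range of $\Pi_{[(1-\delta)\lambda,\lambda]}$ contains functions vanishing to order $c_\delta\lambda$ at a point. Some geometric hypothesis is also necessary, as plane waves on a torus show.

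Theorem A gives no rate, and it does not prove full support of semiclassical measures. In variable curvature we prove only the following, much easier, strengthening of (1.1).

**Proposition C.** *Let $M$ be a compact real analytic manifold whose geodesic flow has a dense orbit. For small $R>0$,*
$$\lambda^{-1}\log|\Pi_{[0,\lambda]}(z,\bar w)|\to\tau(z)+\tau(w)\quad\text{in }L^1_{\rm loc}(M_R\times M_R).$$

### Method

We attach to $(\psi_k)$ a closed set $\mathcal K$ of geodesics, a version of Sjöstrand's analytic microsupport [Sj]. The key step concerns a recurrent geodesic in $\mathcal K$. If a direction is orthogonal to all unstable horocycles through it that lie in $\mathcal K$, then the stable horocycle in that direction lies in $\mathcal K$. We apply this to the normal directions of a totally geodesic submanifold. With Ratner's theorem, it forces $\mathcal K$ to be empty or everything.

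The use of Ratner theory in this subject comes from [ADM, KM]. The uncertainty principle of Section 2 is modeled on Kashiwara's watermelon theorem. Its proof adapts Cohen's plurisubharmonic weights [C] and the harmonic measure iteration of Bourgain–Dyatlov [BD].

## 2. A directional uncertainty principle

Put $\hat f(\xi)=\int_{\mathbb R^d}f(y)e^{-i\xi\cdot y}dy$. In this section $A\lesssim B$ means $A\le C\mu^CB$, where $\mu$ is a large parameter.

For real $\omega\in C_c^\infty(\mathbb R^d)$, $\theta\in S^{d-1}$ and $s\in\mathbb R$, define
$$N\omega(\theta,s)=\int_{\mathbb R}\hat\omega(\rho\theta)e^{i\rho s}|\rho|^d\,d\rho,\qquad\|\omega\|_*=\sup|N\omega|.$$
Set $N(\omega+\mathrm{const})=N\omega$. A change of variables gives
$$N[r\omega(\cdot/r)](\theta,s)=N\omega(\theta,s/r).\tag{2.1}$$
For $\omega\in C_c^\infty(\mathbb R^d\setminus0)$, put $I\omega(\theta)=\int_{\mathbb R}\omega(t\theta)t^{-2}dt$.

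**Lemma 2.1.** *If $\omega\in C_c^\infty(\mathbb R^d\setminus0)$ and $I\omega\equiv0$, then $\|\sum_jr_j\omega(\cdot/r_j)\|_*\le C(\omega)$ for every finite sequence with $0<r_{j+1}\le r_j/2$.*

*Proof.* By (2.1), it suffices to show $|N\omega(\theta,s)|\le C\min(|s|,|s|^{-1})$. One integration by parts gives the bound $C/|s|$. Since $N\omega$ is uniformly Lipschitz in $s$, it remains to prove $N\omega(\theta,0)=0$.

Odd functions contribute to neither $I\omega$ nor $N\omega(\theta,0)$, so we may assume that $\omega$ is even. Then
$$h(\rho\theta)=\rho\int_0^\rho\omega(t\theta)t^{-2}dt\qquad(\rho>0)$$
belongs to $C_c^\infty(\mathbb R^d\setminus0)$, and $\omega=y\cdot\nabla h-h$. Hence $\rho^d\hat\omega(\rho\theta)=-\partial_\rho(\rho^{d+1}\hat h(\rho\theta))$, which has integral zero over $(0,\infty)$. ∎

**Lemma 2.2.** *Let $\omega\in C_c^\infty(\mathbb R^d)+\mathbb R$ be real, with $\omega(0)=0$. For each $\mu\ge1$ there is an entire function $\mathfrak m$, nonnegative on $\mathbb R^d$, with $\mathfrak m(y)\ge\frac12$ for real $|y|\le c/\mu$, such that*
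$$\mathfrak m(y)\le C(1+\mu|y|)^{6d}e^{\mu\omega(y)},$$
$$|\mathfrak m(y+i\eta)|\le C(1+\mu|y+i\eta|)^{6d}\exp\mu\big(\sup\omega+C_d\|\omega\|_*|\eta|\big).$$
*Here $c,C$ are independent of $\mu$, and $C_d$ depends only on $d$.*

*Proof.* Write $\omega=\omega_0+b$ with $\omega_0\in C_c^\infty$. The real continuous function
$$U_\theta(s+it)=\int_{\mathbb R}\hat\omega_0(\rho\theta)e^{i\rho s-|\rho t|}|\rho|^{d-1}d\rho$$
satisfies $(\partial_s^2+\partial_t^2)U_\theta=-2N\omega(\theta,s)\delta_0(t)$. So $U_\theta+\|\omega\|_*|t|$ is subharmonic. Evaluate it at $\theta\cdot(y+i\eta)$ and integrate against $\frac12(2\pi)^{-d}d\theta$. It follows that
$$\begin{aligned}U(y+i\eta)&=b+(2\pi)^{-d}\int\hat\omega_0(\xi)e^{i\xi\cdot y-|\xi\cdot\eta|}d\xi+C_d\|\omega\|_*|\eta|\\&=\frac1\pi\int_{\mathbb R}\frac{\omega(y+t\eta)}{1+t^2}dt+C_d\|\omega\|_*|\eta|\end{aligned}$$
is plurisubharmonic. It is Lipschitz, even in $\eta$, and equal to $\omega$ on $\mathbb R^d$.

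The weight $\varphi(z)=\mu U(z/\mu)$ vanishes at $0$ and has Lipschitz constant independent of $\mu$. Hörmander's extension theorem [H, Theorem 4.4.3], applied to the subspace $\{0\}$, gives an entire $F$ with
$$F(0)=1,\qquad\int_{\mathbb C^d}|F|^2e^{-\varphi}(1+|z|^2)^{-3d}\le C.$$
The mean value inequality gives $|F(z)|^2\le C(1+|z|)^{6d}e^{\varphi(z)}$. Take $\mathfrak m(z)=F(\mu z)\overline{F(\mu\bar z)}$. The lower bound near $0$ follows from Cauchy's estimate. ∎

**Proposition 2.3.** *Let $X\subset\mathbb R^d$ be closed and let $\mathbf e$ be a unit vector. Assume:*

*(H1) every line through $0$ contained in $X$ is orthogonal to $\mathbf e$;*

*(H2) for every compact $Q$ disjoint from $X$ there are arbitrarily small $r>0$ with $rQ\cap X=\emptyset$.*

*Let $\xi_1\in\mathbb R\mathbf e$ and $0<\delta\le1$. Then there are a compact set $Q$ disjoint from $X$ and $\epsilon_0\in(0,1]$ such that the following holds for all large $\mu$. If*
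$$\|u\|_{L^2}\le1,\qquad|u|\le e^{-\mu}\text{ on }Q,\qquad|\hat u(\mu\xi)|\le e^{-\mu}\text{ for }|\xi-\xi_1|\le\delta,$$
*then*
$$\Big|\int u(y)e^{-\mu|y|^2/2+\mu\zeta\cdot y}dy\Big|\le e^{-\epsilon_0\mu}\qquad(\zeta\in\mathbb C^d,\ |\zeta|\le\epsilon_0).$$

*Proof.* Changing the sign of $\mathbf e$ if necessary, write $\xi_1=-D\mathbf e$ with $D\ge0$. Choose $c_0\in(0,1)$ so that the slit $[-1,0]$ has harmonic measure at least $3/4$ in the slit unit disc at every point of $(0,c_0]$. The two-constants theorem then gives:

(∗) If $f$ is entire, $|f|\le e^A$ on the unit disc and $|f|\le e^{-A}$ on $[-1,0]$, where $A>0$, then $|f|\le e^{-A/2}$ on $[0,c_0]$.

**Step 1: the weight.** Fix a smooth $\beta$ supported in the unit ball, with $0\le\beta\le1$ and $\beta(0)=1$. Choose $\kappa>0$ so that
$$C_d\kappa\|\beta\|_*(D+1)/c_0\le\delta/8.$$
Choose $h\ge0$ in $C_c^\infty(\{\mathbf e\cdot y\ne0\})$ with $h\ge1$ on $\{|\mathbf e\cdot y|\ge1,\ |y|\le1/\kappa\}$.

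By (H1), no line with direction in $\operatorname{supp}Ih$ lies in $X$. By compactness there is a smooth $h_0\ge0$, with compact support $Q_0$ disjoint from $X\cup\{0\}$, such that $Ih_0>0$ on $\operatorname{supp}Ih$. Put
$$\Omega_1(y)=h_0(y)\frac{Ih}{Ih_0}\Big(\frac y{|y|}\Big)-h(y),\qquad\Omega(y)=\Omega_1(y)+\beta(\kappa y)-1,$$
where the quotient is $0$ outside $\operatorname{supp}Ih$. Then $I\Omega_1\equiv0$ and $\Omega(0)=0$. Outside $Q_0$ we have $\Omega\le0$, and $\Omega\le-1$ where also $|\mathbf e\cdot y|\ge1$.

Let $L$ be a large integer and let $a=(D+1)/(c_0L)$. By (H2), choose $r_1,\dots,r_L\in(0,1]$ with $r_{j+1}\le r_j/2$ such that $Q_1=\bigcup_jr_jQ_0$ is disjoint from $X$. Set
$$\omega(y)=a\sum_{j=1}^Lr_j\Omega(y/r_j).$$
Lemma 2.1 and (2.1) give $\|\omega\|_*\le aC(\Omega_1)+aL\kappa\|\beta\|_*$. Also $\sup\omega\le2a\sup\Omega$. Since $\Omega$ does not depend on $L$, we can fix $L$ so large that
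$$C_d\|\omega\|_*\le\delta/4,\qquad\sup\omega\le\delta^2/100,\qquad a\le\delta^2/50.\tag{2.2}$$
Let $Q$ be the closed $\epsilon$-neighborhood of $Q_1$, with $\epsilon\le\delta/4$ so small that $Q\cap X=\emptyset$.

**Step 2: a windowed Fourier transform.** Take $\mathfrak m$ from Lemma 2.2. Put $\mathcal G(y)=e^{-\mu|y|^2/2}$, $W_0=\mathfrak m\mathcal G$ and $W=W_0\mathbf 1_{\mathbb R^d\setminus Q_1}$. The properties of $\Omega$ and $\mathfrak m$ give
$$\|W\|_{L^2}\lesssim1,\qquad\|W\|_{L^2(|\mathbf e\cdot y|\ge r_j)}\lesssim e^{-\mu ar_j},\qquad\int W\mathcal G\ge c\mu^{-d}.\tag{2.3}$$
Define
$$F(x,\xi)=\int u(y)W(y-x)e^{-i\mu\xi\cdot(y-x)}dy.$$
Then $|F|\lesssim1$ on $\mathbb R^{2d}$. We claim that
$$|F(x,\xi)|\lesssim e^{-\mu\delta^2/50}\qquad(|x|\le\epsilon,\ |\xi-\xi_1|\le\delta/2).\tag{2.4}$$
Since $|u|\le e^{-\mu}$ on $Q$, it suffices to prove this with $W_0$ in place of $W$. For $|\xi|\ge\delta/2$, shift the contour to $\eta=-(|\xi|-\delta/4)\xi/|\xi|$. By (2.2),
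$$|\hat W_0(\mu\xi)|\lesssim(1+|\xi|)^{6d}\exp\mu\Big(\frac{\delta^2}{100}-\frac12\Big(|\xi|-\frac\delta4\Big)^2\Big).$$
Moreover $|\hat W_0|\lesssim e^{\mu\delta^2/100}$ everywhere. Apply Parseval's identity, using the hypothesis on $\hat u$ in the ball of radius $\mu\delta$ about $\mu\xi_1$, and Cauchy–Schwarz outside it. Since $\frac1{32}-\frac1{100}>\frac1{50}$, this proves (2.4).

**Step 3: propagation along $\mathbf e$.** Fix $|x|,|\xi|\le\epsilon$ and put $f(t)=F(x,\xi+t\mathbf e)$. Let $f_j$ be the part of this integral over $|\mathbf e\cdot(y-x)|\le r_j$. It is entire, and (2.3) gives
$$|f_j(t)|\lesssim e^{\mu r_j|\operatorname{Im}t|},\qquad|f-f_j|\lesssim e^{-\mu ar_j}\text{ on }\mathbb R.$$
Put $t_j=-D+(j-1)c_0a$ and $r_{L+1}=r_L/2$. We show by induction that
$$|f|\lesssim e^{-\mu ar_j}\quad\text{on }[-D-a,t_j],\qquad j=1,\dots,L+1.$$
The case $j=1$ follows from (2.2) and (2.4). Given the case $j$, apply (∗) with $A=\mu ar_j$ to $z\mapsto f_j(t_j+az)$, divided by a power of $\mu$. This gives $|f_j|\lesssim e^{-\mu ar_j/2}$ on $[t_j,t_{j+1}]$, and hence the case $j+1$.

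Since $t_{L+1}=1$, we may take $t=0$. Thus $|F(x,\xi)|\lesssim e^{-\mu ar_{L+1}}$ for $|x|,|\xi|\le\epsilon$.

**Step 4: change of window.** Let $\Theta(y)=\mathcal G(y)e^{\mu\zeta\cdot y}$ and
$$A(x,\xi)=\int\Theta(y)\mathcal G(y-x)e^{i\mu\xi\cdot(y-x)}dy.$$
Fourier inversion in $\xi$ gives
$$\Big(\int W\mathcal G\Big)\int u\Theta=\Big(\frac\mu{2\pi}\Big)^d\iint F(x,\xi)A(x,\xi)\,dx\,d\xi.$$
A Gaussian integration gives
$$|A|=(\pi/\mu)^{d/2}\exp\mu\Big(\tfrac12|\operatorname{Re}\zeta|^2-\tfrac14|x-\operatorname{Re}\zeta|^2-\tfrac14|\xi+\operatorname{Im}\zeta|^2\Big).$$
For $|\zeta|\le\epsilon/2$, Step 3 and (2.3) therefore yield
$$\Big|\int u\Theta\Big|\lesssim e^{\mu|\zeta|^2/2}\big(e^{-\mu ar_{L+1}}+e^{-\mu\epsilon^2/16}\big).$$
All constants are independent of $u$. Choosing $\epsilon_0$ small finishes the proof. ∎

## 3. Boundary distributions

In Sections 3–6, $M$ is hyperbolic and $d=n-1$. Passing to the orientation cover, we may assume $M=\Gamma\backslash\mathbb H^n$ with $\Gamma\subset G=SO_0(1,n)$.

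We use the hyperboloid model for the form $[z,w]=z_0w_0-z_1w_1-\dots-z_nw_n$, extended complex bilinearly. Put $o=(1,0,\dots,0)$ and
$$B=\{b\in\mathbb R^{n+1}:[b,b]=0,\ [o,b]=1\}\cong S^d.$$
The tube $M_{\pi/2}$ is $\Gamma\backslash\Xi$. Here $\Xi$ is the open subset of the complex quadric $[z,z]=1$ consisting of the points
$$z=x\cos\tau+iv\sin\tau,\qquad(x,v)\in S\mathbb H^n,\quad0\le\tau<\pi/2.$$
All eigenfunctions extend holomorphically to $\Xi$ (see [KS]). If $\vartheta$ is the angle at $x$ between $v$ and the direction of $b$, then
$$[z,b]=[x,b](\cos\tau-i\sin\tau\cos\vartheta).\tag{3.1}$$

For $\lambda_j>d/2$, put $\nu_j=(\lambda_j^2-d^2/4)^{1/2}$ and $s_j=-d/2+i\nu_j$. Let $\pi_j$ be the representation $\pi_j(g)f=f\circ g^{-1}$ on functions on the forward light cone that are homogeneous of degree $s_j$. With the $L^2(B)$ norm, this is the irreducible unitary spherical principal series.

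We use the automorphic functionals of Bernstein–Reznikov [BR]. Let $\mathcal R$ be the right regular representation on $L^2(\Gamma\backslash G)$. Both $\langle\mathcal R(g)\phi_j,\phi_k\rangle$ and $\delta_{jk}\langle\pi_j(g)1,1\rangle$ are radial eigenfunctions on $\mathbb H^n$, with the same eigenvalue and the same value at $o$. They are therefore equal. Hence there are equivariant isometries
$$\iota_j:L^2(B)\to L^2(\Gamma\backslash G),\qquad\iota_j(1)=\phi_j,$$
with mutually orthogonal ranges.

For smooth $f$, let $T_jf$ be the value of $\iota_jf$ at the identity coset. The Lie algebra acts in $\pi_j$ by first order operators with coefficients $O(1+\nu_j)$. Sobolev's inequality on the compact manifold $\Gamma\backslash G$ thus gives a fixed $l$ with
$$|T_jf|\le C(1+\nu_j)^l\|f\|_{C^l(B)}.\tag{3.2}$$
Equivariance gives $\iota_jf(g)=T_j(\pi_j(g)f)$. In particular $T_j$ is $\Gamma$-invariant, and $\phi_j(z)=T_j([z,\cdot]^{s_j})$ on $\mathbb H^n$, hence on $\Xi$. By (3.1) and (3.2),
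$$|\phi_j(z)|\le C(1+\nu_j)^Ce^{\nu_j\tau(z)}\quad\text{locally uniformly on }\Xi.\tag{3.3}$$

## 4. The microsupport

Fix a sequence of unit vectors $\psi=\sum\hat\psi_j\phi_j\in\mathcal H^\lambda$ with $\lambda\to\infty$. We omit its index, and all estimates are meant for large $\lambda$ in the sequence. From now on, $A\lesssim B$ means $A\le\lambda^CB$.

Put $\sigma_j=\nu_j/\lambda$ and $J=[9/10,1]$, and let $\sum'$ be the sum over $\sigma_j\in J$. For $f(b,\sigma)$ on $B\times J$, set
$$\mathbf Tf={\sum}'\hat\psi_jT_j\big(f(\cdot,\sigma_j)\big).$$
By (3.2) and Weyl's law,
$$|\mathbf Tf|\lesssim\sup_{\sigma\in J}\|f(\cdot,\sigma)\|_{C^l(B)}.\tag{4.1}$$

An oriented geodesic is a pair $\gamma=(b_+,b_-)$ of distinct points of $B$. A *phase at $\gamma$* is a function $\Phi(b,\sigma)$, holomorphic in a complex neighborhood of $\mathbf p=(b_+,1)$, such that at $\mathbf p$
$$\operatorname{Re}\Phi=0,\qquad d_b\Phi=i\,d_b\log[b_-,b],\qquad d_b^2\operatorname{Re}\Phi<0,\qquad\partial_\sigma\operatorname{Re}\Phi>0.$$
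Derivatives here are taken in real directions. Near $\mathbf p$ in $B\times J$ we then have
$$\operatorname{Re}\Phi\le-c\big(|b-b_+|^2+1-\sigma\big).\tag{4.2}$$
A *cutoff* is a smooth function on $B\times J$, equal to $1$ near $\mathbf p$ and supported where (4.2) holds.

Call $\Phi$ *negligible* if, for every small complex neighborhood $U$ of $\mathbf p$ and every cutoff $\chi$ supported in $U$, there is $c>0$ such that
$$|\mathbf T(\chi fe^{\lambda\Phi})|\le e^{-c\lambda}\sup_U|f|\qquad\text{for all holomorphic }f\text{ on }U.\tag{4.3}$$
By (4.1), (4.2) and Cauchy's estimates, it suffices to check one cutoff for each $U$. The estimate is uniform in $f$, so $f$ may depend on $\lambda$.

**Lemma 4.1.**

*(a) Let $q=(q_1,\dots,q_n)$ be holomorphic coordinates centered at $\mathbf p$, and let $A$ be holomorphic with $A(\mathbf p)\ne0$. Suppose that for some cutoff*
$$|\mathbf T(\chi Aq^\alpha e^{\lambda\Phi})|\lesssim C^{|\alpha|}e^{-c\lambda}\qquad(|\alpha|\le\lambda).$$
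*Then $\Phi$ is negligible.*

*(b) If one phase at $\gamma$ is negligible, then all phases at $\gamma$ are.*

*(c) The set $\mathcal K$ of oriented geodesics whose phases are not negligible is closed and $\Gamma$-invariant.*

*Proof.* (a) By (4.1) and (4.2), the hypothesis holds for every cutoff of small support, with other constants. Let $|f|\le1$ on $U$. Then $f/A$ is uniformly bounded on a fixed polydisc $|q_i|<R$. Take $\chi$ supported in $|q_i|<R/4$.

The Taylor coefficients of $f/A$ are $O(R^{-|\alpha|})$. The remainder after degree $N$ is $O(2^{-N})$ in $C^l$ on $\operatorname{supp}\chi$. So for $N\le\lambda$,
$$|\mathbf T(\chi fe^{\lambda\Phi})|\lesssim C^Ne^{-c\lambda}+2^{-N}.$$
Take $N=\lfloor\epsilon\lambda\rfloor$ with $\epsilon$ small.

(b) Let $\Phi_0$ be negligible and let $\Phi_1$ be another phase at $\gamma$. Subtracting imaginary constants, assume both vanish at $\mathbf p$. For $\zeta$ in a complex neighborhood of $[0,1]$, the function $\Phi_\zeta=\Phi_0+\zeta(\Phi_1-\Phi_0)$ is a phase at $\gamma$, and (4.2) holds uniformly.

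For small $U$ and $|f|\le1$, the holomorphic function $\zeta\mapsto\mathbf T(\chi fe^{\lambda\Phi_\zeta})$ is therefore $\lesssim1$ on this neighborhood. It is exponentially small near $\zeta=0$, by (4.3) with amplitude $fe^{\lambda\zeta(\Phi_1-\Phi_0)}$. By the two-constants theorem it is exponentially small at $\zeta=1$, uniformly in $f$.

(c) Under the representations $\pi_j$, an element $g\in G$ carries $\chi fe^{\lambda\Phi}$ to a function of the same form with phase
$$(g\Phi)(b,\sigma)=\Phi\Big(\frac{g^{-1}b}{[o,g^{-1}b]},\sigma\Big)+i\sigma\log[o,g^{-1}b].$$
Since $[b_-,g^{-1}b]=[gb_-,b]$, this is a phase at $g\gamma$. The $\Gamma$-invariance of $\mathcal K$ now follows from that of the $T_j$.

Suppose $\Phi$ is negligible and $g$ is near the identity. Then $g\Phi-\Phi$ is uniformly small on $U$. Let $q$ be coordinates on $U$ centered at the base point of $g\Phi$. Applying (4.3) to $q^\alpha e^{\lambda(g\Phi-\Phi)}$ and using (a), we find that $g\Phi$ is negligible. As $G$ is transitive on oriented geodesics, the complement of $\mathcal K$ is open. ∎

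**Lemma 4.2.** *Let $z_*=x\cos\tau_*+iv\sin\tau_*\in\Xi$ with $\tau_*>0$. Suppose $|\psi|\le e^{(\tau_*-c)\lambda}$ on a fixed neighborhood of $z_*$, for some $c>0$. Then the geodesic through $(x,v)$ is not in $\mathcal K$.*

*Proof.* Call a family of functions *small* if it obeys a bound of this type, with a common $c$ and a common neighborhood. By (3.3), $\psi'=\sum'\hat\psi_j\phi_j$ is small.

The operator $P=\lambda^{-2}(\Delta-d^2/4)-1$ has holomorphic coefficients on the quadric, and $P\phi_j=(\sigma_j^2-1)\phi_j$. Cauchy's estimates on $m$ nested polydiscs give, on a fixed smaller neighborhood,
$$|P^m\psi'|\le\big(C(1+m^2/\lambda^2)\big)^me^{(\tau_*-c)\lambda}.$$
Let $f$ be holomorphic with $|f|\le1$ on $\mathbb D=\{|\sigma-1|<\frac12\}$. Then $f(\sqrt{1+t})=\sum f_mt^m$ with $|f_m|\le2^m$. Since $|\sigma_j^2-1|\le\frac14$, truncation at degree $N\le\lambda$ and (3.3) give
$$\Big|{\sum}'\hat\psi_jf(\sigma_j)\phi_j(z)\Big|\lesssim C^Ne^{(\tau_*-c)\lambda}+2^{-N}e^{\lambda\tau(z)}.$$
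Take $N=\lfloor\epsilon\lambda\rfloor$ with $\epsilon$ small, and then shrink the neighborhood. With $s=-d/2+i\lambda\sigma$, we conclude that the family
$$z\mapsto\mathbf T\big(f(\sigma)[z,b]^s\big),\qquad\sup_{\mathbb D}|f|\le1,$$
is small on the quadric.

It is also small on a full neighborhood of $z_*$ in $\mathbb C^{n+1}$. Indeed, a nearby point is $e^hz'$ with $z'$ on the quadric and $h$ small. The extra factor $e^{hs}$ is $O(e^{2|h|\lambda})$ on $\mathbb D$ and can be absorbed into $f$.

Let $\ell_1,\dots,\ell_d$ be a basis of $\{x,v\}^\perp$. The functions $q_i=[\ell_i,b]/[z_*,b]$ are coordinates centered at the point $b_+\in B$ proportional to $x+v$. Differentiating in $z$ along the $\ell_i$ gives
$$\partial_\ell^\alpha[z,b]^s\big|_{z=z_*}=s(s-1)\cdots(s-|\alpha|+1)\,q^\alpha[z_*,b]^s.$$
Each factor $s-k$ has modulus at least $\lambda/2$ on $\mathbb D$. We may therefore take
$$f=\frac{(\sigma-1)^m(\lambda/2)^{|\alpha|}}{s(s-1)\cdots(s-|\alpha|+1)}.$$
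For $|\alpha|\le\lambda$ and $m\ge0$, Cauchy's estimates give
$$e^{-\lambda\tau_*}\big|\mathbf T\big((\sigma-1)^mq^\alpha[z_*,b]^s\big)\big|\le\alpha!\,(C/\lambda)^{|\alpha|}e^{-c\lambda}\le C^{|\alpha|}e^{-c\lambda}.$$

Now $e^{-\lambda\tau_*}[z_*,b]^s=[z_*,b]^{-d/2}e^{\lambda\Phi}$, where $\Phi=i\sigma\log[z_*,b]-\tau_*$. By (3.1),
$$\operatorname{Re}\Phi=\sigma\arctan(\tan\tau_*\cos\vartheta)-\tau_*,$$
which is negative on $B\times J$ except at $(b_+,1)$. Also $2z_*=e^{i\tau_*}(x+v)+e^{-i\tau_*}(x-v)$, and $[x+v,b]$ vanishes to second order at $b_+$. So $\Phi$ is a phase at the geodesic through $(x,v)$. By (4.1) we may insert a cutoff in the moment bounds, and Lemma 4.1(a) applies. ∎

## 5. Horocycles in the microsupport

Choose future null vectors $p_\pm$ with $[p_+,p_-]=1$, and identify $\{p_+,p_-\}^\perp$ with Euclidean $\mathbb R^d$. Put
$$p_\pm(x)=p_\pm+x+\tfrac12|x|^2p_\mp.$$
Define $n_y^\pm\in G$ by $n^\pm_yp_\pm(x)=p_\pm(x+y)$; this element fixes $p_\mp$. Let $a_t\in G$ fix $\mathbb R^d$ and send $p_\pm$ to $e^{\pm t}p_\pm$.

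Let $\gamma_0$ be the geodesic given by the null rays $(p_+,p_-)$. Set
$$\hat K=\{\Gamma g:g\gamma_0\in\mathcal K\},\qquad X_g=\{y:\Gamma gn_y^+\in\hat K\},\qquad Y_g=\{\xi:\Gamma gn_\xi^-\in\hat K\}.$$
The set $\hat K$ is compact and invariant under the frame flow $a_t$. The sets $X_g$ and $Y_g$ are its unstable and stable slices. Since $a_tn_y^+a_{-t}=n^+_{e^{-t}y}$, we have $X_{ga_t}=e^tX_g$.

Regard a Schwartz function $f$ on $\mathbb R^d$ as the smooth vector of $\pi_j$ with value $f(x)$ at $p_+(x)$. Its norm is a fixed multiple of $\|f\|_{L^2(\mathbb R^d)}$, and
$$\pi_j(a_tn_y^+)f(x)=e^{-ts_j}f(e^tx-y).\tag{5.1}$$
For an integer $m\ge0$ and $\operatorname{Re}w\ge0$, define
$$S^m_{g,w}(f)={\sum}'\hat\psi_j(\sigma_j-1)^me^{\lambda w(\sigma_j-1)}\,\iota_jf(g).$$
Let $\mathcal G_\xi(x)=e^{-\lambda|x|^2/2-i\lambda\xi\cdot x}$. As a function on $B\times J$, the product $e^{\lambda w(\sigma-1)}\mathcal G_\xi$ equals $[o,p_+(x)]^{d/2}e^{\lambda\Phi}$, where
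$$\Phi=-\tfrac12|x|^2-i\xi\cdot x+w(\sigma-1)-i\sigma\log[o,p_+(x)].\tag{5.2}$$
We have $[p_-(\xi),p_+(x)]=1-\xi\cdot x+\frac14|\xi|^2|x|^2$. So for $\operatorname{Re}w>0$, (5.2) is a phase at $n_\xi^-\gamma_0$. This remains true if $|x|^2$ is multiplied by a positive constant.

**Lemma 5.1.** *The following hold uniformly in $m$.*

*(a) $|S^m_{g,w}(\mathcal G_0)|\lesssim1$ for all $g$ and $\operatorname{Re}w\ge0$.*

*(b) If $\xi_1\notin Y_{g_1}$, then $|S^m_{g,w}(\mathcal G_\xi)|\le e^{-c\lambda}$ for $(g,w,\xi)$ near $(g_1,1,\xi_1)$.*

*(c) If $\hat Q$ is compact and disjoint from $\hat K$, then $|S^m_{g,1+it}(\mathcal G_0)|\lesssim e^{-c\lambda/t^2}$ for $\Gamma g\in\hat Q$ and $t\ge1$, with $c$ independent of $t$.*

*Proof.* (a) This follows from (4.1), since $g$ may be taken in a compact subset of $G$.

(b) We are applying $\mathbf T$ to the $g$-translate of $(\sigma-1)^me^{\lambda w(\sigma-1)}\mathcal G_\xi$. Its phase $\Phi_1$ at $(g_1,1,\xi_1)$ is negligible. Fix a small $U$ and a cutoff $\chi$ for $\Phi_1$. For nearby parameters, the part cut off by $1-\chi$ is exponentially small by (4.1). In the remaining part the phase is uniformly close to $\Phi_1$ on $U$, and $|\sigma-1|\le1$ there. So (4.3) applies.

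(c) By (b) and compactness, $S^m_{g,w}(\mathcal G_0)$ is exponentially small near $w=1$, uniformly on $\hat Q$. Use (a) and the three circles theorem in the variable $\zeta=(w-1)/(w+1)$. At $w=1+it$ we have $\log(1/|\zeta|)=\frac12\log(1+4/t^2)\ge c/t^2$. ∎

Call $g$ *recurrent* if $\Gamma ga_t\to\Gamma g$ along some sequence $t\to+\infty$.

**Proposition 5.2.** *Let $g$ be recurrent with $\Gamma g\in\hat K$. If a unit vector $\mathbf e$ is orthogonal to every line through $0$ contained in $X_g$, then $\mathbb R\mathbf e\subset Y_g$.*

*Proof.* Suppose $\xi_1\in\mathbb R\mathbf e\setminus Y_g$. By Lemma 5.1(b), there are $c>0$ and $\delta\in(0,1]$ with
$$|S^m_{g,1}(\mathcal G_\xi)|\le e^{-c\lambda}\qquad(|\xi-\xi_1|\le\delta).\tag{5.3}$$

The set $X_g$ satisfies (H1) by assumption. A compact set $Q$ disjoint from $X_g$ is also disjoint from $X_{ga_t}=e^tX_g$ whenever $\Gamma ga_t$ is close enough to $\Gamma g$. So recurrence gives (H2).

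Take $Q$ and $\epsilon_0$ from Proposition 2.3. Let $\hat Q$ be a compact neighborhood of $\{\Gamma gn_y^+:y\in Q\}$ disjoint from $\hat K$. Decrease $c$ so that Lemma 5.1(c) holds for $\hat Q$.

Put $r=(e^{2t}-1)^{-1/2}$ and $y'=y/\sqrt{1+r^2}$. By recurrence we can fix $t\ge1$, independent of $\lambda$, such that
$$2r<c/t^2,\qquad\Gamma ga_tn^+_{y'}\in\hat Q\quad\text{for all }y\in Q.$$
Set $\mu=r\lambda$ and
$$u(y)=S^m_{g,1}\big(x\mapsto\mathcal G_0(x)\mathcal G_0(x/r-y)\big).$$
Completing the square gives $\mathcal G_0(x)\mathcal G_0(x/r-y)=\mathcal G_0(e^{-t}y)\mathcal G_0(e^tx-y')$. By (5.1),
$$|u(y)|=e^{-td/2}\,\mathcal G_0(e^{-t}y)\,\big|S^m_{ga_tn^+_{y'},\,1+it}(\mathcal G_0)\big|.$$
Lemma 5.1 now gives $\|u\|_{L^2}\lesssim1$, and $|u|\lesssim e^{-2\mu}$ on $Q$. A Gaussian integration gives
$$\hat u(\mu\xi)=(2\pi/\lambda)^{d/2}e^{-\lambda r^2|\xi|^2/2}S^m_{g,1}(\mathcal G_\xi).$$
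By (5.3), $|\hat u(\mu\xi)|\lesssim e^{-2\mu}$ for $|\xi-\xi_1|\le\delta$. Thus Proposition 2.3 applies to $\lambda^{-C}u$, uniformly in $m$.

With $\varkappa=1+1/(r+r^2)$, another Gaussian integration gives
$$\int u(y)e^{-\mu|y|^2/2+\mu\zeta\cdot y}dy=\Big(\frac{2\pi}{\lambda(1+r)}\Big)^{d/2}e^{\frac{\lambda r^2\zeta\cdot\zeta}{2(1+r)}}\,S^m_{g,1}\Big(e^{-\lambda\varkappa|x|^2/2+\lambda\zeta\cdot x/(1+r)}\Big).$$
For $|\zeta|\le\epsilon_0$, the left side is $\lesssim e^{-\epsilon_0r\lambda}$. The exponential prefactor on the right has modulus at least $e^{-\epsilon_0r\lambda/2}$. Cauchy's estimates in $\zeta$ therefore give
$$\big|S^m_{g,1}\big(x^\alpha e^{-\lambda\varkappa|x|^2/2}\big)\big|\lesssim\alpha!\,(C/\lambda)^{|\alpha|}e^{-\epsilon_0r\lambda/2}$$
for all $\alpha$ and $m$.

After inserting a cutoff, these are the bounds required in Lemma 4.1(a) for a phase at $g\gamma_0$, in the $g$-translates of the coordinates $(x,\sigma-1)$. Hence $g\gamma_0\notin\mathcal K$, a contradiction. ∎

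## 6. The microsupport is empty or everything

Call a totally geodesic subspace $\Sigma\subset\mathbb H^n$ of dimension at least $2$ *periodic* if its stabilizer in $\Gamma$ acts cocompactly on it. There are countably many periodic subspaces, since each is determined by its finitely generated stabilizer.

For a unit vector $\mathbf e\in\mathbb R^d$, let $P_{\mathbf e}$ be the plane $\mathbb H^n\cap\operatorname{span}(p_+,p_-,\mathbf e)$. It contains all the geodesics $n^\pm_{t\mathbf e}\gamma_0$.

We use the following consequence of Ratner's theorem [R]. It is [KM, Theorem 1.2], lifted to $\mathbb H^n$. The two signs are exchanged by reversing geodesics.

**Orbit closure theorem.** *For every $g\in G$, every $\mathbf e$ and either sign, there is a periodic subspace $\Sigma\supset gP_{\mathbf e}$ all of whose oriented geodesics lie in the closure of $\Gamma\cdot\{gn^\pm_{t\mathbf e}\gamma_0:t\in\mathbb R\}$.*

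**Proposition 6.1.** *If $\mathcal K\ne\emptyset$, then $\mathcal K$ contains every oriented geodesic.*

*Proof.* Let $\mathcal S$ be the family of periodic subspaces all of whose oriented geodesics lie in $\mathcal K$. If a line $\mathbb R\mathbf e$ lies in $X_g$ or in $Y_g$, the orbit closure theorem puts $gP_{\mathbf e}$ inside a member of $\mathcal S$. The line then lies in both $X_g$ and $Y_g$.

Let $g$ be recurrent with $\Gamma g\in\hat K$. The lines through $0$ in $X_g$ must span $\mathbb R^d$. Otherwise, choose $\mathbf e$ orthogonal to all of them. Proposition 5.2 gives $\mathbb R\mathbf e\subset Y_g$, hence $\mathbb R\mathbf e\subset X_g$, which is absurd. We have shown:

(†) For such $g$, the members of $\mathcal S$ containing $g\gamma_0$ do not all lie in one proper totally geodesic subspace.

The nonempty compact invariant set $\hat K$ contains a recurrent point, so $\mathcal S\ne\emptyset$. Choose $\Sigma\in\mathcal S$ of maximal dimension, with stabilizer $\Gamma_\Sigma$. The space
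$$\Gamma_\Sigma\backslash\{g\in G:g\gamma_0\subset\Sigma\}$$
is a compact principal $SO(d)$-bundle over the unit tangent bundle of $\Gamma_\Sigma\backslash\Sigma$. The flow $a_t$ preserves the measure given by Liouville measure on the base and Haar measure on the fibers. By Poincaré's theorem, almost every such $g$ is recurrent.

By maximality, every other member of $\mathcal S$ meets $\Sigma$ in a proper subspace or not at all. Since $\mathcal S$ is countable, for almost every such $g$ the only member of $\mathcal S$ containing $g\gamma_0$ is $\Sigma$. Now (†) forces $\Sigma=\mathbb H^n$. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** By (3.3) and Weyl's law, $v_k\le\tau+o(1)$ locally uniformly. The implication (iii)⇒(ii) is immediate.

Suppose (i) fails. Along a subsequence, $\|\Pi_{[(1-\delta)\Lambda_k,\Lambda_k]}\psi_k\|\le e^{-c\Lambda_k}$ for some $c,\delta>0$. Then (3.3) gives
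$$v_k\le\max\big(\tau-c,(1-\delta)\tau\big)+o(1)$$
locally uniformly, so (ii) fails.

Finally, assume (i) and suppose (iii) fails. The $v_k$ are plurisubharmonic and locally uniformly bounded above. So a subsequence either tends locally uniformly to $-\infty$, or converges in $L^1_{\rm loc}$ to a plurisubharmonic $v\le\tau$ with $v\not\equiv\tau$. In the second case the open set $\{v<\tau\}$ contains a nonreal point, and Hartogs' lemma applies near it. In both cases the subsequence satisfies the hypothesis of Lemma 4.2.

By Lemma 4.2 and Proposition 6.1, this subsequence has $\mathcal K=\emptyset$. Lemma 5.1(b) and the compactness of $\Gamma\backslash G$ give
$$\sup_g|S^0_{g,1}(\mathcal G_0)|\le e^{-c\lambda}.$$
Square this and integrate over $\Gamma\backslash G$. The $\iota_j$ are isometries with orthogonal ranges, and $\|\mathcal G_0\|^2$ is a fixed multiple of $\lambda^{-d/2}$. Hence
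$${\sum}'|\hat\psi_j|^2e^{2(\nu_j-\lambda)}\lesssim e^{-2c\lambda}.$$
For $0<\delta<\min(c,1/10)$, this gives $\|\Pi_{[(1-\delta)\lambda,\lambda]}\psi\|\lesssim e^{-(c-\delta)\lambda}$, contradicting (i). ∎

**Proof of Corollary B.** Part 1 follows from (iii) and the Poincaré–Lelong formula.

For part 2, suppose that along a subsequence $\psi_k$ vanishes to order at least $\epsilon\Lambda_k$ at points $x_k\to x$. Schwarz's lemma gives $v_k(z)\le C+\epsilon\log|z-x_k|$ in a fixed complex coordinate ball. By (iii), $\tau(z)\le C+\epsilon\log|z-x|$. This is impossible because $\tau\ge0$.

If part 3 fails, there are $\delta_k\to0$, $\Lambda_k\ge k$ and unit vectors $\psi_k\in\mathcal H^{\Lambda_k}$ with
$$\|\Pi_{[(1-\delta_k)\Lambda_k,\Lambda_k]}\psi_k\|>e^{-\delta_k\Lambda_k},\qquad\|\psi_k\|_{L^2(E)}<e^{-\epsilon\Lambda_k}.$$
The first inequality gives (i), hence (iii). The upper regularization of $\limsup v_k$ is then $\tau$. By Bedford–Taylor [BT], the set $\{\limsup v_k<\tau\}$ is pluripolar, so it meets the maximally totally real submanifold $M$ in a null set.

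On the other hand, the second inequality, Chebyshev's inequality and the Borel–Cantelli lemma give $\limsup v_k\le-\epsilon/2$ almost everywhere on $E$. This is a contradiction. ∎

**Proof of Proposition C.** Take $R$ so small that (1.1) holds on $M_R$, with the locally uniform upper bound of [Z2]. The functions
$$V_\lambda(z,w)=\lambda^{-1}\log|\Pi_{[0,\lambda]}(z,\bar w)|$$
are plurisubharmonic in $(z,\bar w)$. By Cauchy–Schwarz they are at most $\tau(z)+\tau(w)+o(1)$, and by (1.1) they tend to $2\tau$ on the diagonal. They are therefore precompact in $L^1_{\rm loc}$. Every plurisubharmonic limit $V$ satisfies
$$V(z,w)\le\tau(z)+\tau(w),\qquad V(w,w)=2\tau(w),$$
since $V$ dominates the pointwise upper limit of the corresponding subsequence.

Let $\gamma$ be a unit speed geodesic with dense orbit. Its complexification $\gamma(t+is)$, $0<s<R$, is a holomorphic curve with dense image in $M_R$, on which $\tau=s$. For $w$ on this curve, the function
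$$t+is\mapsto V(\gamma(t+is),w)-s-\tau(w)$$
is subharmonic, nonpositive, and zero at one point. It therefore vanishes identically. So $V(z,w)=\tau(z)+\tau(w)$ on a dense set, and by upper semicontinuity everywhere. ∎
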